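\documentclass[12pt]{amsproc}
\usepackage{amssymb}

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{problem}[theorem]{\sc Problem}

\newcommand{\En}{\mathcal E}
\newcommand{\Ex}{\mathbb E}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[On the length of a finite group]{On the length of a finite group and of its shortest law}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 {\it Mathematics Subject Classification.} 20D10, 20E10, 20P05}
\thanks{Keywords: finite groups; group laws; Fitting height; nonsoluble length}

\begin{document}

\begin{abstract}
Let $\nu(G)$ be the length of a shortest nontrivial law of a finite group $G$. We prove that the generalized Fitting height of $G$ is at most $C\log\nu(G)$, where $C$ is an absolute constant. The same bound follows for the nonsoluble length, as conjectured by Fumagalli, Leinen and Puglisi. Both bounds are best possible up to the value of $C$. We also show that random elements of the $n$-fold iterated wreath product of groups of order $p$ satisfy no relation of length at most $c^n$, for an absolute constant $c>1$, and we confirm a conjecture of Gamburd, Hoory, Shahshahani, Shalev and Vir\'ag.
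\end{abstract}
\maketitle

\section{Introduction}

A law satisfied by a finite group restricts the number of layers from which the group can be built. The classical instance is the work of Hall and Higman \cite{HH} on the law $x^e=1$, where the $p$-length of a $p$-soluble group is bounded by a multiple of $\log e$. In this paper we obtain logarithmic bounds for two length parameters of a finite group satisfying an arbitrary law.

The \emph{nonsoluble length} $\lambda(G)$ is the least number of nonsoluble factors in a normal series of $G$ whose factors are soluble or are direct products of nonabelian simple groups. The \emph{generalized Fitting height} $h^*(G)$ is the number of times one must factor out the generalized Fitting subgroup to reach the trivial group. We have $\lambda(G)\le h^*(G)$, and for soluble groups $h^*(G)$ is the Fitting height $h(G)$. We write $\nu(G)$ for the least length of a nontrivial reduced word that is a law in $G$.

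Khukhro and Shumyatsky \cite{KS} bounded $\lambda(G)$ in terms of the soluble subgroups of $G$. Detomi and Shumyatsky \cite{DS} bounded both $\lambda(G)$ and $h^*(G)$ in terms of the 2-generator subgroups. As regards laws, Fumagalli, Leinen and Puglisi \cite{FLP} settled a conjecture of Larsen by proving that $\lambda(G)<\nu(G)$, and they conjectured in turn that $\lambda(G)=O(\log\nu(G))$. For soluble groups, Leinen and Puglisi \cite{LP} obtained the bound $h(G)<5\nu(G)$. Our main result replaces both linear bounds by logarithmic ones, and in particular proves the conjecture from \cite{FLP}.

\begin{theorem}\label{a}
There is an absolute constant $C$ such that every finite group $G$ satisfies
$$\lambda(G)\le h^*(G)\le C\log\nu(G).$$
\end{theorem}

Only the constant can be improved, since the iterated wreath product of $n$ copies of $A_5$ has nonsoluble length $n$ and exponent dividing $30^n$. Alternating the groups $C_2$ and $C_3$ gives soluble examples.

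The theorem forces the laws of these wreath products to be exponentially long. The analogous question has been studied for the $n$-fold iterated wreath product $W_n(p)$ of groups of order $p$, which acts on the $p^n$ leaves of a rooted tree. The lower bounds for the lengths of its laws in \cite{G,Br} are linear in $n$. Gamburd, Hoory, Shahshahani, Shalev and Vir\'ag \cite{G} placed the girth of its random Cayley graphs between a multiple of $\log\log|W_n(p)|$ and a power of $\log|W_n(p)|$. We show that the girth is also bounded below by a power of $\log|W_n(p)|$.

\begin{theorem}\label{b}
Let $x_1,\dots,x_d$ be independent uniformly random elements of $W_n(p)$.
\begin{itemize}
\item[(a)] Fix a leaf and a reduced word of length $\ell\ge1$ in $x_1,\dots,x_d$. With probability at least $1-2\ell^{26}(2/3)^n$, the images of the leaf under the $\ell+1$ initial segments of the word are distinct.
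\item[(b)] There is an absolute constant $c>1$ such that, for fixed $d$, the probability that $x_1,\dots,x_d$ satisfy a nontrivial relation of length at most $c^n$ tends to $0$ as $n\to\infty$.
\end{itemize}
\end{theorem}

Part (a) proves the conjecture in \cite[Section 5]{G} that, with probability at least $1/2$, a word of length $\ell$ has a section at depth $O(\log\ell)$ in which no letter is repeated. Part (b) and the results of \cite{DS} suggest a question that we leave open.

\begin{problem}
Is there $c>1$ such that every finite group $G$ has two elements satisfying no nontrivial relation of length less than $c^{h^*(G)}$?
\end{problem}

As in \cite{Ab,G,FLP,LP}, we follow a point along the initial segments of a word and try to remove the self-intersections of the resulting path. The argument in \cite{G} removes a closest repetition at each level. We instead give a loop of length $L$ the cost $L^{-25}$ and show that a fixed proportion of the total cost is lost at each level. Complex characters allow us to compare these costs for different actions of a soluble group.

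The classification of finite simple groups enters only in Section 3, through a theorem from \cite{KS}. No attempt is made to optimize constants.

\section{Proof of Theorem \ref{a} for soluble groups}

Let $G$ be a finite group. Fix a reduced word $w=y_1\cdots y_\ell$, where $\ell\ge1$ and each $y_k$ is one of the letters $x_1^{\pm1},\dots,x_d^{\pm1}$. Choose $g_0\in G$ and values for $x_1,\dots,x_d$ in $G$ independently and uniformly, and put $g_k=g_{k-1}y_k$. For every $s$ the tuple $(g_s,x_1,\dots,x_d)$ is uniformly distributed. The distribution of $g_sg_t^{-1}$ is invariant under conjugation. All actions are on the right.

For a function $f$ on $G$ put
$$\En(f)=\sum_{0\le s,t\le\ell,\ s\ne t}|s-t|^{-25}\,\Ex f(g_sg_t^{-1}).$$
The \emph{mass} of a random set of pairs $s<t$ is the expected sum of $(t-s)^{-25}$ over that set. We write $1_H$ for the indicator function of $H$. Whenever indices $s<i<t$ are under consideration, we put
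$$u_k=g_ig_k^{-1},$$
and $\sum_{k\ne i}$ denotes a sum over $s\le k\le t$ with $k\ne i$.

Let $H\le G$ and $f\ge0$. Call a pair $s<t$ \emph{$(H,f)$-crowded} if $t-s\ge2$, $Hg_s=Hg_t$, and $\sum_{k\ne i}f(u_k)\ge1$ for every $i$ with $s<i<t$.

\begin{lemma}\label{crowd}
The $(H,f)$-crowded pairs have mass at most
$$(\En(1_H)+\En(f))/4000.$$
\end{lemma}

\begin{proof}
Fix $g_0,\dots,g_\ell$. Call $(s,t)$ a gap if $t$ is the first index after $s$ with $Hg_s=Hg_t$. Any other pair $s<t$ with $Hg_s=Hg_t$ spans $r\ge2$ consecutive gaps, of lengths $L_1,\dots,L_r$ say. By convexity,
$$(L_1+\dots+L_r)^{-25}\le r^{-26}(L_1^{-25}+\dots+L_r^{-25}).$$
For each $r$ a gap is used by at most $r$ such pairs. So these pairs have mass at most $\sum_{r\ge2}r^{-25}\En(1_H)\le\En(1_H)/4000$.

Let $(s,t)$ be a crowded gap of length $L$. At least $L/4$ integers $i$ satisfy $L/3\le i-s\le2L/3$. Summing over them, we get
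$$L^{-25}\le4L^{-26}\sum_i\sum_{k\ne i}f(g_ig_k^{-1}).$$
In every term $L\ge\frac32\max(i-s,|i-k|)$. Add these inequalities over all crowded gaps. At most one gap begins at each $s$. Hence, with $b=|i-k|$, the total coefficient of the term indexed by $(i,k)$ is at most
$$4(2/3)^{26}\sum_{a\ge1}\max(a,b)^{-26}\le8(2/3)^{26}b^{-25}<b^{-25}/4000.$$
Taking expectations completes the proof.
\end{proof}

To a pair $s<t$ we attach the following elements of $\mathbb ZG$, which are translates of Fox derivatives \cite{Fox}:
$$\partial_j=\sum_{s<k\le t,\ y_k=x_j}g_{k-1}\ -\sum_{s<k\le t,\ y_k=x_j^{-1}}g_k\qquad(1\le j\le d).$$
The conditions on $y_k$ refer to letters, not to their values. We have $\sum_j\partial_j(x_j-1)=g_t-g_s$.

Let $v$ be a vector in a $G$-module. The pair $(s,t)$ is \emph{null} for $v$ if $v\partial_j=0$ for all $j$. It is null for a subspace $M$ if it is null for all $v\in M$. Let $\alpha(v)$ and $\alpha(M)$ be the masses of the respective sets of null pairs.

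If $(s,t)$ is null for $v\ne0$, then $t-s\ge2$ and $vg_s=vg_t$. Moreover, for $s<i<t$ there is a relation
\begin{equation}\label{rel}
v+\sum_{k\ne i}c_k\,vu_k^{-1}=0,
\end{equation}
where the coefficients $c_k\in\{0,\pm1\}$ depend only on $w,s,t,i$. Indeed, let $y_i=x_j^{\pm1}$. Both $\partial_j$ and $\partial_jx_j$ are signed sums of elements $g_k$, with no index repeated because $w$ is reduced. The index $i$ occurs in one of them, and we multiply that one by $\pm g_i^{-1}$.

\medskip
For the rest of this section $G$ is soluble. Let $G=N_0\ge N_1\ge\cdots$ be its lower nilpotent series, so that $N_{j+1}=\gamma_\infty(N_j)$. The \emph{height} of a $G$-set, module or character is the least $n$ such that $N_n$ acts trivially. This is the Fitting height of the induced group. The orbit of a nonzero vector in an irreducible module has the same height as the module.

\begin{lemma}\label{deg}
There is an absolute constant $0<\gamma\le1$ with the following properties, where $1\le j\le n$.
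\begin{itemize}
\item[(a)] In a transitive $G$-set of height $n$, the orbits of $N_{n-j}$ have size at least $2^{\gamma j}$.
\item[(b)] In an irreducible module $U$ of height $n-1$, the nonzero $N_{n-j}$-submodules have dimension at least $2^{\gamma j}/4$. If $0\ne\tau\in U$ and $B$ is a subspace of $U$, the proportion of $a\in N_{n-j}$ with $\tau a\in B$ is at most $4\cdot2^{-\gamma j}\dim B$.
\end{itemize}
\end{lemma}

\begin{proof}
A soluble permutation group of degree $D$, or a soluble irreducible linear group of dimension $D$, has derived length $O(\log 2D)$ \cite{Di}. The orbits in (a) are conjugate, so $N_{n-j}$ induces a group of Fitting height $j$ on each. Likewise, by Clifford's theorem, it induces a group of Fitting height $j-1$ on each irreducible submodule in (b). This gives the bounds on size and dimension.

For the last assertion, let $\tau a_1,\dots,\tau a_D$ with $a_i\in N_{n-j}$ be a basis of the span of $\tau N_{n-j}$. For each $a$, at most $\dim B$ of the vectors $\tau a_ia$ lie in $B$. Now average over $a$.
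\end{proof}

We fix some absolute constants. For an integer $J\ge0$ put
$$m=m(J)=\lceil2^{\gamma J/20}\rceil.$$
Choose $J_0\ge4$ so that $m\ge20$ and $2^{\gamma J}\ge4m^{18}$ whenever $J\ge J_0$. Then choose $\rho<1$ so close to $1$ that
$$\rho^{-J_0}\le1.005,\qquad\rho^{-3}\le2^{\gamma/20},\qquad(1-\rho)\sum_{j\ge1}\rho^{-j}2^{-\gamma j/2}\le0.01.$$
In particular $\rho^{-3J}\le m(J)$ for all $J$.

For an irreducible complex character $\theta$ of $G$, of height $h(\theta)$, put
$$e(\theta)=\sum_{s\ne t}|s-t|^{-25}\,\frac{|\Ex\,\theta(g_sg_t^{-1})|}{\theta(1)}.$$
Let $\beta=\max_\theta e(\theta)\rho^{-h(\theta)}$ and $\beta_n=\beta\rho^n$. Thus $\beta>0$ and $e(\theta)\le\beta_{h(\theta)}$. Our aim is to show that equality is impossible when $h(\theta)\ge5$.

\begin{lemma}\label{spec}
Let $\xi,\eta$ be vectors in a unitary $G$-module of height at most $n$, and let $\Pi_j$ be the orthogonal projection onto the fixed space of $N_{n-j}$. Then $f(g)=\ip{\xi g}{\eta}$ satisfies
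$$|\En(f)|\le\beta_n\Big(\|\xi\|\|\eta\|+(1-\rho)\sum_{j=1}^n\rho^{-j}\|\xi\Pi_j\|\|\eta\Pi_j\|\Big).$$
If $H$ is a point stabilizer in a transitive $G$-set $\Omega$ of height $n$, and the $\theta$-isotypic component of $\mathbb C\Omega$ has dimension $p_\theta|\Omega|$, then
\begin{equation}\label{perm}
\En(1_H)\le\sum_\theta p_\theta e(\theta)\le\sum_\theta p_\theta\beta_{h(\theta)}\le1.01\beta_n.
\end{equation}
\end{lemma}

\begin{proof}
By Schur's lemma, the expectation of $g_sg_t^{-1}$ acts on the $\theta$-isotypic component as the scalar $\Ex\,\theta(g_sg_t^{-1})/\theta(1)$. Therefore
$$|\En(f)|\le\sum_\theta e(\theta)\|\xi_\theta\|\|\eta_\theta\|\le\sum_\theta\beta_{h(\theta)}\|\xi_\theta\|\|\eta_\theta\|,$$
where $\xi_\theta,\eta_\theta$ are the isotypic components. Substitute
$$\beta_{n-i}=\beta_n\Big(1+(1-\rho)\sum_{j=1}^i\rho^{-j}\Big)$$
and apply the Cauchy--Schwarz inequality for each $j$. For \eqref{perm}, take $\xi=\eta$ to be the basis vector of $\mathbb C\Omega$ with stabilizer $H$. Then $\|\xi_\theta\|^2=p_\theta$, and $\|\xi\Pi_j\|^2\le2^{-\gamma j}$ by Lemma \ref{deg}(a).
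\end{proof}

The following construction is a variant of the Hall--Higman reduction \cite{HH}. Let $X$ be a quotient of $G$ of Fitting height $n\ge2$, and let $F$ and $K$ be the images of $N_{n-1}$ and $N_{n-2}$ in $X$. Then $F$ is nilpotent and $F=[F,K]\ne1$. Fix a normal subgroup $Q$ of $X$, contained in $F$ and minimal subject to $Q=[Q,K]\ne1$. It is a $q$-group for some prime $q$. Fix a chief factor $Q/Q_0$ of $X$ and put
$$E=O_q(F),\qquad Z=[Q,E],\qquad U(X)=\operatorname{Hom}(Q/Q_0,\mathbb F_q).$$
By minimality $Q_0$ lies in the hypercentre of $K$, so it is centralized by $F$ and by $O^q(K)$. Since $F$ centralizes chief factors, $Z\le Q_0$. The module $U(X)$ is irreducible of height $n-1$.

We also regard the elements of $U(X)$ as linear characters of $Q$, over any algebraically closed field of characteristic different from $q$. The action is $(\mu g)(a)=\mu(gag^{-1})$. So if a vector $v$ has \emph{weight} $\mu$, meaning that $va=\mu(a)v$ for all $a\in Q$, then $vg$ has weight $\mu g$. If $X$ acts faithfully and irreducibly on a vector space, the characteristic of that space is not $q$.

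We say that $X$ has \emph{type I} if $Z=1$. In this case $F$ centralizes $Q$, and $Q=[Q,T]\times C_Q(T)$, where $T$ is the Hall $q'$-subgroup of the nilpotent group $K/F$. As $K$ induces a $q$-group on $C_Q(T)$ and $Q=[Q,K]$, we have $C_Q(T)=1$. Hence $Q_0=1$, and $U(X)$ is the full character group of $Q$.

We say that $X$ has \emph{type II} if $Z\ne1$. Let $\zeta$ be a nontrivial linear character of $Z$, and let $Y$ be its stabilizer in $G$. The characters $a\mapsto\zeta([a,z])$ of $Q$, for $z\in E$, form a nonzero $Y$-invariant subspace $M_\zeta$ of $U(X)$. This subspace is also $N_{n-2}$-invariant. Indeed, $O^q(K)$ fixes $\zeta$, and it has the same image on $U(X)$ as $K$, because $K$ acts there as a $q'$-group.

Let $n-J$ be the height of the orbit of $\zeta$, so that $J\ge1$, and let $m=m(J)$. Put
$$Y_0=\begin{cases}Y&\text{if }J<J_0,\\ \{g\in Y:\dim M_\zeta(g-1)\le5m\}&\text{if }J\ge J_0.\end{cases}$$

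\begin{lemma}\label{rank}
In this notation, $\En(1_Y)\le1.01m\beta_n$ and $\En(1_{Y_0})\le1.03\beta_n$.
\end{lemma}

\begin{proof}
By \eqref{perm}, $\En(1_Y)\le1.01\rho^{-J}\beta_n$. It remains to treat $Y_0$ when $J\ge J_0$.

We use the known fact (compare \cite{Se}) that if $g\ne1$ lies in a primitive soluble linear group of dimension $D$ over a finite field, then $g-1$ has rank at least $D/4$. Here is the reason. The abelian normal subgroups are cyclic, and their nontrivial elements fix no nonzero vector. The Fitting subgroup $L$ contains its centralizer, and $L'$ is cyclic by P.~Hall's theorem \cite[III.13.10]{Hu}. So for suitable $a,b\in L$ one of $g$, $[g,a]$, $[g,a,b]$ is a nontrivial element of $Z(L)$ or $L'$. Taking a commutator at most doubles the rank in question.

Let $M$ be an irreducible $Y$-submodule of $M_\zeta$. Since $N_{n-J}\le Y$, Lemma \ref{deg}(b) gives $\dim M\ge m^{18}$. Write $M$ as a direct sum of subspaces permuted transitively by $Y$, each primitive for its stabilizer. By the fact above, an element $g\in Y$ centralizes all the summands except a proportion at most $4\dim M(g-1)/\dim M$. For $g\in Y_0$ this is less than $0.01$.

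Let $\mu\ne0$ lie in one of the summands. Then $0.99\cdot1_{Y_0}$ is at most the average of the indicator functions of the stabilizers in $G$ of the vectors in $\mu Y$. By \eqref{perm}, $\En(1_{Y_0})\le1.01\beta_{n-1}/0.99\le1.03\beta_n$.
\end{proof}

\begin{lemma}\label{sub}
Let $V$ be an irreducible $G$-module of height $n\ge2$ over a finite field, and let $M$ be a nonzero $N_{n-1}$-submodule. Then $\alpha(M)\le\beta_n/100$.
\end{lemma}

\begin{proof}
Put $X=G/C_G(V)$ and let $H$ be the stabilizer of a nonzero vector of $M$. By Lemma \ref{crowd} and \eqref{perm}, it suffices to find $f\ge0$ with $\En(f)\le3\beta_n$ such that all pairs null for $M$ are $(H,f)$-crowded. Extend scalars to the algebraic closure.

If $X$ has type I, then $M$ contains a nonzero vector of some weight $\mu\ne0$. The relation \eqref{rel} for this vector forces some $u_k$ with $k\ne i$ to fix $\mu$. So we take for $f$ the indicator function of the stabilizer of $\mu$.

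Suppose that $X$ has type II. Let $\zeta$ be a character of $Z$ occurring in $M$; it is nontrivial. Take $f=1_{Y_0}+m^{-1}1_Y$, so that $\En(f)\le3\beta_n$ by Lemma \ref{rank}. Suppose that $(s,t)$ is null for $M$ and that $\sum_{k\ne i}f(u_k)<1$ for some $s<i<t$. Then $I=\{k\ne i:u_k\in Y\}$ has fewer than $m$ elements, and $u_k-1$ has rank greater than $5m$ on $M_\zeta$ for each $k\in I$.

Let $\overline Q$ be the quotient of $Q$ by the common kernel of the characters in $M_\zeta$. It is the dual of $M_\zeta$, and $\zeta([a,b])$ defines an alternating form on it. We choose elements $a_k\in Q$, for $k\in I$, such that in $\overline Q$
\begin{itemize}
\item all the $a_k$ and $a_k^{u_k}$ are mutually orthogonal;
\item the commutators $[a_k,u_k]$ are linearly independent.
\end{itemize}
This can be done one index at a time. The vectors $a\in\overline Q$ for which $[a,u_k]$ lies in the span of the earlier commutators form a subspace of codimension greater than $4m$. Work in a complement to it. Orthogonality of $a$ and $a^{u_k}$ to the earlier vectors imposes at most $4(m-1)$ linear conditions. On the remaining space, of dimension at least $3$, orthogonality of $a$ and $a^{u_k}$ is one homogeneous quadratic equation. It has a nonzero solution by the Chevalley--Warning theorem.

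The elements $a_k$ and $a_k^{u_k}$ all commute on the $\zeta$-eigenspace of $Z$ in $V$. They therefore have a common eigenvector $v\in M$ in that eigenspace. Replacing $v$ by $vz$, with $z\in E$, multiplies the eigenvalues by an arbitrary character in $M_\zeta$. So we may assume that no $[a_k,u_k]$ fixes $v$. Then $vu_k^{-1}$ is an eigenvector of $a_k$, whose eigenvalue $\kappa_k$ differs from that of $v$.

Project \eqref{rel} onto the $\zeta$-eigenspace and apply $\prod_{k\in I}(a_k-\kappa_k)$. The first term becomes a nonzero multiple of $v$ and all other terms vanish. This is a contradiction.
\end{proof}

Let $\mathcal C(X)$ be the set of irreducible complex characters of $X$ whose kernel does not contain $Q$ in type I, or does not contain $Z$ in type II. All of them have height $h(X)$.

\begin{lemma}\label{char}
Let $X$ be a quotient of $G$ of Fitting height $n\ge3$, and let $\theta\in\mathcal C(X)$.
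\begin{itemize}
\item[(a)] If $X$ has type I, then $e(\theta)\le2\alpha(\mu)$ for some $0\ne\mu\in U(X)$.
\item[(b)] If $X$ has type II, then $e(\theta)\le0.8\beta_n$.
\end{itemize}
\end{lemma}

\begin{proof}
We work in $X$. Fix $s<t$ and put $u=g_tg_s^{-1}$. Keep $g_s$ fixed and replace each $x_j$ by $a_jx_j$, where the $a_j$ are independent and uniform in $Q$. This preserves the distribution of $u$. It replaces $u$ by $bu$, where $b\in Q$ satisfies
\begin{equation}\label{pert}
\mu(b)=\prod_j(\mu\partial_j)(a_j)\qquad\text{for all }\mu\in U(X).
\end{equation}

(a) Let $\mu$ be a constituent of $\theta|_Q$, with stabilizer $H$, and let $\theta_\mu$ be the character of $H$ on the $\mu$-eigenspace. Clifford's theorem and invariance under conjugation give
$$\Ex\,\theta(u)/\theta(1)=\Ex\big(1_H(u)\theta_\mu(u)\big)/\theta_\mu(1).$$
For $u\in H$ we have $\theta_\mu(bu)=\mu(b)\theta_\mu(u)$. By \eqref{pert}, the average of $\mu(b)$ over the $a_j$ is zero unless $(s,t)$ is null for $\mu$. This proves (a).

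(b) Let $\zeta$ be a constituent of $\theta|_Z$. The displayed formula holds with $Y,\theta_\zeta$ in place of $H,\theta_\mu$. Define $\overline Q$ as in the previous proof. For $a\in Q$ and $z\in E$ we have $\theta_\zeta(a)=\theta_\zeta(a^z)=\zeta([a,z])\theta_\zeta(a)$. So $\theta_\zeta(a)=0$ unless $a$ is trivial in $\overline Q$. Thus elements of $Q$ with distinct images in $\overline Q$ act on the $\zeta$-eigenspace as orthonormal operators for the normalized trace form. By Bessel's inequality, for $u\in Y$,
$$\sum_a|\theta_\zeta(au)/\theta_\zeta(1)|^2\le1$$
whenever $a$ runs over a set of elements of $Q$ with distinct images in $\overline Q$.

Let $r$ be the codimension in $M_\zeta$ of the space of vectors for which $(s,t)$ is null. By \eqref{pert}, the image of $b$ is uniform on a subgroup of $\overline Q$ of order $q^r$. Over each element of this subgroup choose $a$ maximizing $|\theta_\zeta(au)|$. The Cauchy--Schwarz inequality now gives
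$$|\Ex\,\theta(u)|/\theta(1)\le\Ex\big(1_Y(u)2^{-r/2}\big).$$
If $r=0$, the pair is null for $M_\zeta$. If $u\in Y\setminus Y_0$, then $J\ge J_0$ and $r\ge\dim M_\zeta(u-1)>5m$. Hence
$$e(\theta)\le2\alpha(M_\zeta)+2^{-1/2}\En(1_{Y_0})+2^{-5m/2}\En(1_{Y\setminus Y_0}).$$
By Lemma \ref{sub}, applied to $U(X)$, and Lemma \ref{rank}, this is at most $(0.021+0.73+0.001)\beta_n$.
\end{proof}

Part (a) leads to a vector that we cannot choose, and it may involve many weights. To handle it we use the uncertainty principle of Donoho and Stark \cite{DoS}, in a form valid in every characteristic.

\begin{lemma}\label{unc}
Let $\chi_1,\dots,\chi_k$ be distinct linear characters of a finite abelian group $A$ over some field, and let $v_1,\dots,v_k$ be vectors over that field, not all zero. Then $\sum_i\chi_i(a)v_i\ne0$ for at least $|A|/k$ elements $a\in A$.
\end{lemma}

\begin{proof}
The function is nonzero, and its translates span a space of dimension at most $k$. The supports of a basis consisting of translates cover $A$.
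\end{proof}

\begin{proposition}\label{vec}
Let $V$ be an irreducible $G$-module of height $n+1\ge3$ over a finite field. Put $X=G/C_G(V)$ and $W=U(X)$. If $X$ and $G/C_G(W)$ both have type I, then $\alpha(v)\le\beta_n/100$ for every nonzero $v\in V$.
\end{proposition}

\begin{proof}
Extend scalars to the algebraic closure. The irreducible summands of $V$ are Galois conjugate, so they have the same kernel. Projecting to one of them, we may assume that $V$ is absolutely irreducible.

The weights of $Q$ on $V$ now form one $G$-orbit $\Lambda\subseteq W\setminus\{0\}$, of height $n$. Write $v=\sum_{\mu\in\Sigma}v_\mu$, where $v_\mu\ne0$ has weight $\mu$. Let $H$ be the stabilizer of $v$, so that $\En(1_H)\le1.01\beta_n$. Put
$$\xi=|\Sigma|^{-1/2}1_\Sigma\in\mathbb C\Lambda,\qquad f_0(g)=\ip{\xi g}{\xi}=|\Sigma g\cap\Sigma|/|\Sigma|.$$
Let $J$ be the largest integer in $[0,n]$ with $\|\xi\Pi_J\|^2\ge\rho^{2J}$, and let $m=m(J)$. Lemma \ref{spec} gives
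\begin{equation}\label{over}
\En(f_0)\le2\rho^{-J}\beta_n.
\end{equation}

For $s<i<t$ and $\mu\in\Sigma$ put $I(\mu)=\{k\ne i:\mu u_k\in\Sigma\}$, where $s\le k\le t$. The average of $|I(\mu)|$ over $\Sigma$ is $\sum_{k\ne i}f_0(u_k)$. If $(s,t)$ is null for $v$, then no $I(\mu)$ is empty, by \eqref{rel}. So null pairs are $(H,f_0)$-crowded. If $J<J_0$, Lemma \ref{crowd} finishes the proof. Assume from now on that $J\ge J_0$.

Call the index $i$ \emph{free} if for every subspace $C\le W$ of dimension at most $m^3$ there is $\mu\in\Sigma$ such that
$$|I(\mu)|<m\qquad\text{and}\qquad\mu u_k-\mu\notin C\ \text{ for all }k\in I(\mu).$$
We first bound the mass of the null pairs having a free index $i$. Fix $g_0,\dots,g_\ell$ and multiply them all on the left by a uniformly random element $a$ of the preimage of $Q$. This preserves their distribution, and it does not change their action on $W$. If the pair becomes null, then $\Sigma g_s=\Sigma g_t$, and \eqref{rel} holds for $va$ and the original $u_k$. The component of weight $\mu\in\Sigma$ gives
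\begin{equation}\label{comp}
v_\mu+\sum_{k\in I(\mu)}c_k\,(\mu u_k-\mu)(a)\,v_{\mu u_k}u_k^{-1}=0.
\end{equation}

Start with $C=0$, choose $\mu$ as in the definition of a free index, and enlarge $C$ by the vectors $\mu u_k-\mu$ with $k\in I(\mu)$. This can be done $m^2$ times. At each step, condition on the values at $a$ of the characters in the old $C$. On the resulting coset in $Q$, the left side of \eqref{comp} involves at most $m$ characters and has nonzero constant term. By Lemma \ref{unc}, the equation fails with conditional probability at least $1/m$. Whether it holds is determined by the characters in the new $C$. So all $m^2$ equations hold with probability at most $(1-1/m)^{m^2}\le2^{-m}$. The pairs in question therefore have mass at most
$$2^{-m}\En(f_0)\le2^{1-m}m\beta_n<0.001\beta_n.$$

We will construct $f\ge0$ with $\En(f)\le13\beta_n$ such that
\begin{equation}\label{goal}
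\sum_{k\ne i}f(u_k)<1\quad\text{implies that $i$ is free.}
\end{equation}
The remaining null pairs are then $(H,f)$-crowded. By Lemma \ref{crowd} they have mass less than $0.004\beta_n$, and the proposition follows.

Let $R$ be the subgroup playing the role of $Q$ in $G/C_G(W)$, and let $U$ be its character group, an irreducible module of height $n-1$. Over the algebraic closure each $\mu\in W$ has components $\mu_\tau$ of weight $\tau\in U\setminus\{0\}$. Put $S(\mu)=\{\tau:\mu_\tau\ne0\}$. The dimension $D$ of the span of $S(\mu)$ is the same for all $\mu\in\Lambda$.

Given a subspace $C\le W$ of dimension at most $m^3$ and a linear ordering of $U$, call $\tau$ \emph{leading} if it is the first element of $S(c)$ for some nonzero $c\in C$. There are at most $m^3$ leading weights, and a vector of $C$ is determined by its components at these weights.

\medskip\noindent\emph{Case 1: $D\le m^{10}$.}
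Put $N=N_{n-J}$. By Lemma \ref{deg}(b), a given $\tau$ belongs to $S(\mu)$ for a proportion at most $m^{-8}$ of the elements $\mu$ of any $N$-orbit in $\Lambda$.

Given $C$, call $\mu\in\Lambda$ exceptional if $\mu+c\in\Lambda$ for some nonzero $c\in C$. In that case $|S(\mu+c)|=|S(\mu)|$, so $S(\mu)$ contains at least half of $S(c)$. For a random ordering of $U$, the set $S(\mu)$ then contains a leading weight with probability at least $1/2$. It follows that the exceptional elements form a proportion at most $2m^{-5}$ of each $N$-orbit.

Let $\delta(\mu)=|\Sigma\cap\mu N|/|\mu N|$. The average of $\delta$ over $\Sigma$ is $\sigma=\|\xi\Pi_J\|^2\ge\rho^{2J}\ge1/m$. Give $\mu\in\Sigma$ the probability $\pi(\mu)=\delta(\mu)/(\sigma|\Sigma|)$. Summing over $N$-orbits, we see that $\mu$ is exceptional with probability at most $2m^{-5}/\sigma<1/2$. By Markov's inequality, $|I(\mu)|\ge m$ with probability at most $\sum_{k\ne i}f_0(u_k)/(m\sigma)$. If $\mu$ is not exceptional, then $\mu u_k-\mu\in C$ implies $\mu u_k=\mu$. Hence \eqref{goal} holds for
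$$f(g)=\frac{2f_0(g)}{m\sigma}+2\pi(\{\mu\in\Sigma:\mu g=\mu\}).$$
By \eqref{perm} and \eqref{over}, $\En(f)\le(4\rho^{-3J}/m+2.02)\beta_n\le7\beta_n$.

\medskip\noindent\emph{Case 2: $D>m^{10}$.}
Say that $\mu,\mu'\in\Lambda$ are \emph{close} if the span of $S(\mu-\mu')$ has dimension at most $8m^3$. We first prove the following statement, for every $g\in G$ and every $C$ as above.
\begin{itemize}
\item[$(*)$] In each $R$-orbit in $\Lambda$, the proportion of $\mu$ such that $\mu g-\mu\in C$ but $\mu g$ is not close to $\mu$ is at most $m^{-5}$.
\end{itemize}
Fix $\mu$ and take $a\in R$ uniformly. The $\tau$-component of $z=\mu ag-\mu a$ is
$$z_\tau=(\tau g^{-1})(a)\,\mu_{\tau g^{-1}}g-\tau(a)\mu_\tau.$$
Fix an ordering of $U$ and condition on $\tau(a)$ and $(\tau g^{-1})(a)$ for all leading $\tau$. This leaves at most one possible value $c\in C$ for $z$. Suppose that the span of $S(c)$ has dimension greater than $8m^3$.

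Let $B$ be the span of the characters whose values at $a$ have been fixed. As long as $\dim B\le4m^3$, there is $\tau\in S(c)$ outside $B+Bg$. Neither $\tau$ nor $\tau g^{-1}$ lies in $B$, and $c_\tau\ne0$. By Lemma \ref{unc}, $z_\tau\ne c_\tau$ with conditional probability at least $1/3$. Now fix the values of these two characters as well and repeat. Initially $\dim B\le2m^3$, so we can make $m^3$ steps. Since $(2/3)^{m^3}\le m^{-5}$, this proves $(*)$.

Next we detect closeness by a matrix coefficient. For $\tau\in S\subseteq U$, let $\omega_S(\tau)$ be the probability that $\tau$ lies outside the span of its predecessors in a random ordering of $S$. (This is the Shapley value of the rank function.) For $T\subseteq S$ we have $\sum_{\tau\in T}\omega_S(\tau)\le\dim\langle T\rangle$, with equality for $T=S$. Also $\omega_S\le\omega_T$ on $T$.

The nonzero components $\mu_\tau$ of the elements of $\Lambda$ form a finite $G$-set. In its complex permutation module, with orthonormal basis $[\mu_\tau]$, define unit vectors
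$$\eta_\mu=\sum_{\tau\in S(\mu)}\big(\omega_{S(\mu)}(\tau)/D\big)^{1/2}[\mu_\tau]\qquad(\mu\in\Lambda).$$
Then $\eta_\mu g=\eta_{\mu g}$. Suppose that $\mu$ and $\mu'$ are close, and let $T$ be the set of $\tau$ with $\mu_\tau=\mu'_\tau\ne0$. On $T$ we have
$$\sqrt{\omega_{S(\mu)}\omega_{S(\mu')}}\ge\min(\omega_{S(\mu)},\omega_{S(\mu')})\ge\omega_{S(\mu)}+\omega_{S(\mu')}-\omega_T.$$
Summing over $T$ gives $\ip{\eta_\mu}{\eta_{\mu'}}\ge1-16m^3/D$. So, with $r=\lceil\sqrt D\rceil$,
\begin{equation}\label{close}
\ip{\eta_\mu}{\eta_{\mu'}}^r\ge1/2\quad\text{whenever $\mu$ and $\mu'$ are close.}
\end{equation}

Put $\varphi_\mu(g)=\ip{\eta_\mu g}{\eta_\mu}^r\ge0$. We claim that $\En(\varphi_\mu)\le1.01\beta_n$. By Lemma \ref{spec}, applied to $\eta_\mu^{\otimes r}$, it suffices to show that the average $A_j$ of $\varphi_\mu$ over $N_{n-j}$ is at most $2^{-\gamma j/2}$ for $1\le j\le n$.

Write $S=S(\mu)$. Since $R$ lies in the image of $N_{n-j}$, the number $A_j=\|\eta_\mu^{\otimes r}\Pi_j\|^2$ is at most the average of $\varphi_\mu$ over $R$. The latter is the probability that $\tau_1(a)=\dots=\tau_r(a)=1$, where $a\in R$ is uniform and the $\tau_l$ are independent with distribution $\omega_S/D$. Each $\tau_l$ lies in the span of its predecessors with conditional probability at most $r/D$. Hence
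$$A_j\le(1/2+r/D)^r\le(2/3)^r\le1/(4D).$$
On the other hand, for $a\in N_{n-j}$,
$$\varphi_\mu(a)\le\ip{\eta_\mu a}{\eta_\mu}\le\sum_{\tau\in S,\ \tau a\in S}\frac{\omega_S(\tau)+\omega_S(\tau a)}{2D}.$$
By Lemma \ref{deg}(b) this gives $A_j\le4D\cdot2^{-\gamma j}$. Multiplying the two bounds proves the claim.

Finally, call an $R$-orbit in $\Lambda$ sparse if $\Sigma$ has density less than $m^{-2}$ in it. Let $\xi'$ be the restriction of $\xi$ to the sparse orbits, and let $\Pi$ be the orthogonal projection onto the $R$-fixed vectors of $\mathbb C\Lambda$. For any $g$ and $C$, the proportion of $\mu\in\Sigma$ with $\mu g\in\Sigma$ and $\mu g-\mu\in C$ is at most
$$f_1(g)=\ip{\xi'g}{\xi}+\ip{\xi g}{\xi'}+\frac2{|\Sigma|}\sum_{\mu\in\Sigma}\varphi_\mu(g)+\frac1m\ip{\xi\Pi g}{\xi\Pi}.$$
Indeed, the first two terms account for those $\mu$ for which $\mu$ or $\mu g$ lies in a sparse orbit. By \eqref{close}, the third accounts for those close to $\mu g$. The fourth accounts for the rest by $(*)$, since the orbits $O$ with neither $O$ nor $Og$ sparse have total size at most $m^4|\Sigma|\ip{\xi\Pi g}{\xi\Pi}$. It follows that $f=f_0/m+f_1$ satisfies \eqref{goal}.

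We have $\|\xi'\Pi_j\|\le\|\xi'\Pi\|\le1/m$ for $j\ge1$, and $\|\xi'\Pi_j\|\le\|\xi\Pi_j\|<\rho^j$ for $j>J$. By Lemma \ref{spec}, each of the first two terms of $f_1$ contributes at most $3\beta_n$ to $\En(f)$. The third contributes at most $2.02\beta_n$. The fourth term and $f_0/m$ each contribute at most $2\rho^{-J}\beta_n/m\le2\beta_n$, as in \eqref{over}. Thus $\En(f)\le13\beta_n$, as required.
\end{proof}

We can now prove the soluble case of Theorem \ref{a}.

\begin{proposition}\label{sol}
Every finite soluble group $G$ satisfies $\rho^{-h(G)}\le2\nu(G)^{26}$.
\end{proposition}

\begin{proof}
Take for $w$ a shortest law of $G$. Choose $\theta$ with $e(\theta)=\beta_n$, where $n=h(\theta)$, and suppose that $n\ge5$. Put $X_0=G/\ker\theta$. For $i=0,1$, if $X_i$ has been defined and has type I, put $X_{i+1}=G/C_G(U(X_i))$. Then $h(X_i)=n-i\ge3$. Let
$$b_i=\max_{\psi\in\mathcal C(X_i)}e(\psi)/\beta_{n-i}.$$
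We have $b_i\le1$, and $b_0=1$ because $\theta\in\mathcal C(X_0)$.

Suppose that $X_i$ has type I, with $i\le1$. By Lemma \ref{char}(a), $b_i\beta_{n-i}\le2\alpha(\mu)\le\En(1_H)$, where $H$ is the stabilizer of some nonzero $\mu\in U(X_i)$. The group $X_{i+1}$ acts faithfully and transitively on the orbit of $\mu$. So the fixed space of any nontrivial normal subgroup of $X_{i+1}$ has at most half the dimension of the permutation module. Thus in \eqref{perm} the numbers $p_\psi$ with $\psi\in\mathcal C(X_{i+1})$ have sum at least $1/2$. We obtain
$$b_i\le\rho^{-1}\Big(1.01-\frac{1-b_{i+1}}2\Big)\le0.52+\frac{b_{i+1}}2.$$

If we reach a group $X_i$ of type II with $i\le2$, then $b_i\le0.8$ by Lemma \ref{char}(b), and so $b_0\le0.98$. Otherwise $X_0,X_1,X_2$ all have type I. Then Lemma \ref{char}(a) and Proposition \ref{vec}, with $V=U(X_0)$, give $b_0\le0.02\rho^{-2}<1$. Both conclusions contradict $b_0=1$.

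Therefore $n\le4$, and $\beta\le\rho^{-4}\sum_{s\ne t}|s-t|^{-25}\le3\ell$. Since $w$ is a law, $g_0=g_\ell$. Applying \eqref{perm} to the regular action, we get
$$2\ell^{-25}\le\En(1_{\{1\}})\le1.01\beta\rho^{h(G)}\le4\ell\rho^{h(G)}.$$
This is the required inequality.
\end{proof}

\section{Proof of Theorem \ref{a}}

We need the following result of Khukhro and Shumyatsky \cite{KS}.

\begin{theorem}\label{ks}
Every finite group $G$ has a soluble subgroup of Fitting height at least $\lambda(G)$.
\end{theorem}

We pass to soluble subgroups by the Frattini argument used in \cite[Lemma 3.1]{DS}. The estimate given there allows $h^*$ to be halved at each step, which is too much for our purpose. The next lemma shows that it drops by at most $2$.

Recall that $G$ is quasinilpotent if $F^*(G)=G$. These groups form a formation closed under normal subgroups and central extensions; see \cite[Section X.13]{HB}. Let $K_0(G)=G$, and let $K_{i+1}(G)$ be the quasinilpotent residual of $K_i(G)$. Then $h^*(G/L)\le i$ if and only if $K_i(G)\le L$.

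\begin{lemma}\label{drop}
Let $R\le S$ be normal subgroups of a finite group $G$, where $R$ is soluble and $S/R$ is a (possibly empty) direct product of nonabelian simple groups. If $R\le H\le G$ and $G=SH$, then $h^*(H)\ge h^*(G)-2$.
\end{lemma}

\begin{proof}
Put $h_p(G)=h^*(G/O_p(G))$. We prove that $h_p(H)\ge h_p(G)-2$ for every prime $p$. The lemma follows on taking $p$ not dividing $|G|$.

Take a counterexample with $|G|$ minimal, and put $n=h_p(G)\ge3$. The hypotheses pass to quotients, so $h_p(G/L)\le h_p(H)+2<n$ for every nontrivial normal subgroup $L$. In particular $O_p(G)=1$. If $R=1$, then $h_p(H)\ge h^*(H)-1\ge h^*(G/S)-1\ge n-2$. Hence $R\ne1$, and $R$ contains a minimal normal subgroup $V$ of $G$. It is a $q$-group with $q\ne p$.

The subgroup $K_{n-1}(G)$ is nontrivial and quasinilpotent, and its image in $G/V$ is a $p$-group. So it is nilpotent, and since $O_p(G)=1$ it equals $V$. Now $K_{n-2}(G)/V$ is quasinilpotent but $K_{n-2}(G)$ is not. Therefore $K_{n-2}(G)$ does not centralize $V$. The proper quotient $X=G/C_G(V)$ thus has $h^*(X)\ge n-1$, and $O_q(X)=1$. By minimality, the image $\overline H$ of $H$ in $X$ satisfies $h_q(\overline H)\ge n-3$.

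The group $V$ embeds as a normal subgroup in $H/O_p(H)$, which acts on it as $\overline H$. The subgroup $F^*(H/O_p(H))$ is nontrivial and induces a $q$-group on $V$. Hence $h_q(\overline H)\le h_p(H)-1$. This gives $h_p(H)\ge n-2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{a}]
Let $k$ be the largest Fitting height of a soluble subgroup of $G$. We show by induction on $\lambda(G)$ that $h^*(G)\le k+2\lambda(G)$. This is clear if $G$ is soluble.

Otherwise let $R$ be the soluble radical and $S/R$ the socle of $G/R$. Let $H/R$ be the normalizer in $G/R$ of a Sylow 2-subgroup of $S/R$. Then $G=SH$ by the Frattini argument, and $H\cap S$ is soluble by the Feit--Thompson theorem \cite{FT}. So $\lambda(H)=\lambda(G/S)=\lambda(G)-1$, and Lemma \ref{drop} completes the induction.

By Theorem \ref{ks}, $h^*(G)\le3k$. We may assume that $G\ne1$, so that $\nu(G)\ge2$. A law of $G$ holds in all its subgroups, so Proposition \ref{sol} gives $\rho^{-k}\le\nu(G)^{27}$. The theorem follows with $C=81/\log(1/\rho)$.
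\end{proof}

\section{Proof of Theorem \ref{b}}

We use only Lemma \ref{crowd} and the relation \eqref{rel}, with $G=W_n(p)$.

\begin{proof}[Proof of Theorem \ref{b}]
(a) By conjugation, the probability in question is the same for all leaves. So we may start the path at $vg_0$, where $v$ is a fixed leaf. Let $v_k$ be the ancestor of $v$ on level $k$, and let $H_k$ be its stabilizer. Regard $v_k$ as a basis vector of the permutation module of level $k$ over $\mathbb F_p$.

Condition on $g_0$ and on the action of $x_1,\dots,x_d$ on level $k<n$. Their action on level $k+1$ is given by independent uniform labels in $\mathbb F_p$, one for each letter $x_j$ and each vertex of level $k$. Suppose that $v_kg_s=v_kg_t$. Then $v_{k+1}g_s=v_{k+1}g_t$ precisely when the signed sum of the labels along this closed path is zero. That sum is a linear form in the labels, with coefficient vectors $v_k\partial_j$. So it vanishes with probability $1/p$, unless $(s,t)$ is null for $v_k$.

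By \eqref{rel}, null pairs are $(H_k,1_{H_k})$-crowded. Lemma \ref{crowd} yields
$$\En(1_{H_{k+1}})\le\tfrac12\En(1_{H_k})+2\alpha(v_k)\le\tfrac23\En(1_{H_k}).$$
Hence $\En(1_{H_n})\le3\ell(2/3)^n$. On the other hand, $\En(1_{H_n})$ is at least $2\ell^{-25}$ times the probability that two of $vg_0,\dots,vg_\ell$ coincide. This proves (a).

(b) Put $c=1.005$, $L=c^n$ and $k=\lfloor n/2\rfloor$. For large $n$ we have $2L^{26}(2/3)^{n-k}\le1/2$. Let $w$ be a reduced word of length $1\le\ell\le L$, and condition on the action of the $x_j$ on level $k$. The sections of the $x_j$ at the vertices of that level, that is, the maps they induce on the subtrees below, are independent uniform elements of $W_{n-k}(p)$.

The section of $w$ at a vertex of level $k$ is a reduced word of length $\ell$ in the sections at the vertices of the path traced by $w$ from that vertex. By (a), it is trivial with probability at most $1/2$. Each of these paths meets at most $(\ell+1)^2$ of them, so at least $2^k/(L+1)^2$ of the paths are pairwise disjoint. The corresponding sections of $w$ are independent. Thus $w$ takes the value $1$ with probability at most $2^{-2^k/(L+1)^2}$.

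There are at most $(2d)^{L+1}$ words to consider. Since $2^k/(L+1)^3\to\infty$, the union bound completes the proof.
\end{proof}

\end{document}
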